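\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts}
\title{The Quasi-Isometry Problem for Coxeter Groups is Unsolvable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\addvspace{10pt}\noindent{\bf Proof:}}{
$\Box$\par\addvspace{10pt}}
\newcounter{examplenum}
\newenvironment{example}{\addvspace{12pt}\refstepcounter{examplenum}
\noindent{\bf Example \arabic{examplenum}.}}{\par\addvspace{12pt}}
\begin{document}
\maketitle

\begin{abstract}
Splittings of a Coxeter group over virtually abelian subgroups can be read from its presentation diagram, and visual splittings are a principal tool in the classification of Coxeter groups. The classification up to isomorphism is now known to be algorithmic. We show that the classification up to quasi-isometry is not, even for right-angled Coxeter groups of bounded dimension.

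From an instance of the infinite Post correspondence problem we construct two right-angled Coxeter groups that are quasi-isometric if and only if the instance has no solution. The two groups have visual graph of groups decompositions with the same tree and the same virtually abelian edge groups, and corresponding vertex groups are quasi-isometric. What cannot be decided is whether the factors by which a map stretches the edge groups can be kept bounded.
\end{abstract}

\section{Introduction}\label{Intro}

The theory of JSJ-decompositions takes a very concrete form for Coxeter groups. Mihalik and Tschantz \cite{MT} showed that every splitting of a Coxeter group can be refined to a {\it visual} one, whose vertex and edge groups are generated by subsets of the Coxeter generators. Mihalik \cite{Mi} then showed that the JSJ-decomposition over virtually abelian subgroups is visual and can be computed. A main purpose of such decompositions is classification. One hopes to compare two groups by comparing first their vertex groups and then the ways these are glued. For isomorphism, the classification has been achieved: Fioravanti \cite{Fi}, using \cite{MT} and ideas from JSJ theory, has completed the solution of the isomorphism problem for Coxeter groups.

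The corresponding question in geometric group theory is the classification of Coxeter groups up to quasi-isometry. It has been studied most for right-angled groups; see Dani's survey \cite{Da}. Two right-angled Coxeter groups are isomorphic only when their defining graphs are \cite{Ra}, but very different graphs can define quasi-isometric groups. Here too visual decompositions have been effective. Dani and Thomas \cite{DT} obtained a computable complete invariant for a class of hyperbolic right-angled Coxeter groups from the JSJ-decomposition over two-ended subgroups. Edletzberger \cite{Ed} extended this approach to non-hyperbolic groups, using work of Cashen and Martin \cite{CM}. Among other graphs of groups with abelian edge groups, Cashen \cite{Ca} gave an algorithm that decides quasi-isometry of tubular groups.

We prove that this program cannot be completed. By the {\it dimension} of a right-angled Coxeter group we mean the dimension of its Davis complex, which is the number of vertices in a largest complete subgraph of the defining graph. The infinite Post correspondence problem, which is unsolvable, is recalled in section \ref{Basic}.

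\begin{theorem}\label{main}
There is no algorithm that decides whether two right-angled Coxeter groups are quasi-isometric. More precisely, from an instance of the infinite Post correspondence problem one can compute the defining graphs of right-angled Coxeter groups $W$ and $W'$ such that:
\begin{enumerate}
\item $W$ and $W'$ are quasi-isometric if and only if the instance has no solution.
\item $W$ and $W'$ have dimension at most $500$.
\item $W$ and $W'$ have visual graph of groups decompositions with the same tree and the same virtually abelian edge groups. Corresponding vertex groups are equal, except for one pair, and the groups of that pair are quasi-isometric.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
The quasi-isometry problem is unsolvable for fundamental groups of compact special cube complexes, and hence for CAT(0) groups. There is no computable function $f$ such that any two quasi-isometric right-angled Coxeter groups with at most $N$ generators admit a quasi-isometry with constants at most $f(N)$.
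\end{corollary}

We know of no earlier result of this kind for Coxeter groups or for CAT(0) groups. Our construction uses flats of large dimension and non-uniform lattices. It does not settle the quasi-isometry problem for hyperbolic or two-dimensional Coxeter groups or for right-angled Artin groups, and it does not settle the commensurability problem.

The proof follows the amounts by which a quasi-isometry stretches certain lines. The logarithms of the stretch factors of the lines through a point form a vector, and these vectors form a bounded set. In section \ref{Add} we describe a vertex group that imposes a linear equation on the vector. Equations alone are not enough. The graph of a decomposition of a Coxeter group is a tree, so there is no stable letter to carry the result of a computation back to its start. The feedback comes instead from the reflection group of the ideal octahedron (section \ref{Refl}). This group is arithmetic, so its quasi-isometries can stretch a cusp by a large factor, but they must then shrink another cusp by a factor at least as large. As a result the convex hull of our vectors has projections that are invariant under reflections. In section \ref{Sys} we show that such conditions can express the boundedness of an orbit of a matrix semigroup. The groups are assembled in section \ref{Groups}.

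Several ingredients are borrowed. Stretch factors along edge groups are used as quasi-isometry invariants in \cite{Ca} and \cite{CM}. Lemma \ref{vertex} is a simple form of the vertex rigidity of Mosher, Sageev and Whyte \cite{MSW}, proved by a growth argument in the spirit of \cite{BGT}. The role of amenability in making a quasi-isometry bijective is due to Whyte \cite{Wh}, and the resulting volume obstruction was exploited by Dymarz \cite{Dy}. We rely on Schwartz's rigidity theorem \cite{Sc}. The matrices of lemma \ref{matrices} combine Dube's coding of correspondence problems by contractions \cite{Du}, a quadratic test of the kind used for probabilistic automata in \cite{BC}, and the restarting device of Blondel and Tsitsiklis \cite{BT}. The new points are the use of an arithmetic vertex group to reflect a stretch factor, and the reduction in theorem \ref{system}.

\section{Basic Facts and Background Results}\label{Basic}

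The {\it right-angled Coxeter group} defined by a finite graph has one generator of order $2$ for each vertex, and two generators commute when their vertices are adjacent. We identify the group with the vertex set of its Cayley graph. A {\it visual} subgroup is one generated by a subset of the generators. Its cosets are convex. We write $N_R(Y)$ for the $R$-neighborhood of $Y$.

The next lemma is the usual description of projections between residues (see section 5.3 of \cite{AB}), together with the fact that distinct generators of a right-angled group are not conjugate.

\begin{lemma}\label{proj}
Suppose $Y$ and $Y'$ are cosets of visual subgroups $\langle S_1\rangle$ and $\langle S_2\rangle$ of a right-angled Coxeter group. Nearest point projection to $Y$ does not increase distances, and it maps $Y'$ onto a coset $Y''$ of a visual subgroup generated by a subset of $S_1\cap S_2$. In particular, $N_R(Y)\cap N_R(Y')\subset N_{2R}(Y'')$. $\square$
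\end{lemma}

Let $D=\mathbb Z_2\ast\mathbb Z_2$. We identify its Cayley graph with $\mathbb Z$, the identity being $0$. Visual copies of $D$ are written $D_j$, and their cosets are called {\it $D_j$-lines}. For a set $I$ of commuting copies, put $D_I=\prod_{j\in I}D_j=\mathbb Z^I$. If $v$ is an integer vector with a coordinate $v_j$ for each $j\in I$, define
$$L_v:D_I\to D_I,\qquad L_v\big((t_j)_{j\in I}\big)=\big(\lfloor 3^{v_j}t_j\rfloor\big)_{j\in I}.$$

A quasi-isometry $\Phi$ {\it preserves $D_j$-lines} if both $\Phi$ and a quasi-inverse send every $D_j$-line to within a uniformly bounded Hausdorff distance of a $D_j$-line. Fix a non-principal ultrafilter $\omega$ on $\mathbb N$. If $\ell:\mathbb Z\to gD_j$ is the parametrization with $\ell(0)=g$, the {\it slope} of $\Phi$ on this line is
$$\lambda_j(g)=\lim_\omega\ \frac{d\big(\Phi(\ell(N)),\Phi(\ell(-N))\big)}{2N}.$$
Slopes are bounded above and away from $0$ in terms of the constants of $\Phi$. A slope does not change if $\Phi$ is moved a bounded distance, or if $g$ is multiplied on the right by an element that lies in $D_j$ or commutes with $D_j$.

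A {\it visual decomposition} of a right-angled Coxeter group is a decomposition as a finite tree of visual subgroups, with inclusions as edge maps. Conversely, suppose right-angled Coxeter groups are amalgamated along visual subgroups in the pattern of a finite tree. Then the result is the right-angled Coxeter group defined by the union of their graphs, and the decomposition is visual (see \cite{MT}). Cosets of vertex and edge groups are called {\it vertex spaces} and {\it edge spaces}. They are indexed by the vertices and edges of the Bass-Serre tree. An edge of that tree divides the Cayley graph into two {\it sides}, which meet in its edge space, and every path from one side to the other meets this edge space. The vertex spaces containing a given point form a translate of the finite tree.

\begin{lemma}\label{vertex}
Suppose $W$ and $W'$ have visual decompositions in which every edge group is a product of at most $n-2$ copies of $D$, and every vertex group has $D^n$ as a visual direct factor. If $\Phi:W\to W'$ is a quasi-isometry, then there is a bijection $Y\mapsto Y'$ of vertex spaces such that the Hausdorff distance from $\Phi(Y)$ to $Y'$ is uniformly bounded.
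\end{lemma}

\begin{proof}
All constants depend only on $\Phi$ and the decompositions. Let $Y$ be a vertex space of $W$, let $F\cong\mathbb Z^n$ be a coset of the factor $D^n$ in $Y$, and let $E$ be an edge space of $W'$. Choose $c$ so that $\Phi$ takes adjacent points to points at most $c$ apart, and put $Z=F\cap\Phi^{-1}(N_c(E))$. Each component of $F-Z$ is mapped into one side of $E$.

A cube of side $r$ in $F$ contains $O(r^{n-2})$ points of $Z$. By the isoperimetric inequality in a grid \cite{BL}, a subset containing between $5\%$ and $95\%$ of the cube has at least a constant times $r^{n-1}$ boundary edges in the cube. So for some fixed large $r$, the complement of $Z$ in each cube of side $r$ has a component containing more than $90\%$ of the cube. These components overlap for cubes that differ by a unit translation. Hence a single component of $F-Z$ is $nr$-dense in $F$. Call the side of $E$ that contains its image {\it large}. Every point of $\Phi(F)$ on the other side lies in $N_R(E)$, for a uniform $R$.

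By growth, $\Phi(F)$ is in no neighborhood of $E$. So the large side is the only side containing points of $\Phi(F)$ arbitrarily far from $E$, and it is the same for all the parallel cosets $F$ that make up $Y$. Orient each edge of the Bass-Serre tree of $W'$ toward its large side. There is no infinite directed ray, since a given point of $\Phi(Y)$ would lie within $R$ of all but finitely many of its edge spaces. So some vertex has all of its edges pointing toward it. If $Y'$ is its vertex space, then $\Phi(Y)\subset N_R(Y')$.

The same holds for a quasi-inverse. No vertex space lies in a neighborhood of another, since it would then lie in a neighborhood of an edge space. The lemma follows.
\end{proof}

\begin{lemma}\label{glue}
Suppose $W$ and $W'$ have visual decompositions, $Y\mapsto Y'$ is an isomorphism of their Bass-Serre trees, and $f_Y:Y\to Y'$ are quasi-isometries of the vertex spaces with uniform constants. Suppose that for each edge space $E$, the two maps given at its ends agree on $E$ up to a uniformly bounded error, and take $E$ to within a uniformly bounded Hausdorff distance of $E'$. Then there is a quasi-isometry $W\to W'$ that is uniformly close to $f_Y$ on each $Y$.
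\end{lemma}

\begin{proof}
The vertex spaces containing a point form a subtree of bounded size, so the values of the $f_Y$ at that point are a bounded distance apart. Choose one of them. Every edge of the Cayley graph lies in a vertex space, so the resulting map is coarsely Lipschitz. Quasi-inverses of the $f_Y$ satisfy the same hypotheses, and combine to give a coarsely Lipschitz quasi-inverse.
\end{proof}

\begin{lemma}\label{bij}
\begin{enumerate}
\item {\rm (Whyte \cite{Wh})} A quasi-isometry between finitely generated non-amenable groups is a bounded distance from a bijection.
\item Suppose $v\in\mathbb Z^I$ and $3^{\sum v_j}=m/m'$. Then there is a bijection
$$D_I\times\{1,\ldots,m\}\to D_I\times\{1,\ldots,m'\}$$
whose first coordinate is a bounded distance from $L_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For part 2, take $a\geq\max|v_j|$. Tile the source by boxes with all sides $3^a$, and the target by boxes with sides $3^{a+v_j}$. Counted with multiplicities $m$ and $m'$, corresponding boxes have the same number of points.
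\end{proof}

The following terminology is used to build quasi-isometries. Suppose $E=D_I$ is a visual subgroup of both $V$ and $V'$, and $B$ is a finite set of integer vectors. A quasi-isometry $f:V\to V'$ is {\it $B$-linear along $E$} if there are a constant $c$ and a bijection $V/E\to V'/E$ with the following property. For each pair of corresponding cosets there are representatives $h$, $h'$ and a vector $v\in B$ such that
$$d\big(f(he),h'L_v(e)\big)\leq c\qquad\hbox{for all }e\in E.$$
We say $f$ {\it starts with} $v$ if the coset $E$ corresponds to $E$, and the inequality holds there for this $v$ with $h=h'=1$.

An {\it instance} of the infinite Post correspondence problem is a finite list of pairs $(\sigma_a,\tau_a)$ of non-empty words in a two letter alphabet. A {\it solution} is an infinite sequence $a_1,a_2,\ldots$ such that
$$\sigma_{a_1}\sigma_{a_2}\cdots=\tau_{a_1}\tau_{a_2}\cdots.$$
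Ruohonen \cite{Ru} proved that no algorithm decides whether an instance has a solution (see also \cite{BC}). By K\"onig's lemma, the instances with no solution are recursively enumerable.

\section{Systems of Equations and Flips}\label{Sys}

A {\it system} consists of a finite set $J$ of variables and finitely many equations and flips.
\begin{enumerate}
\item An {\it equation} has the form $\sum_{j\in I}v_j=c$, where $\emptyset\neq I\subset J$ and $c\in\{0,1\}$.
\item A {\it flip} is a triple $(i,i',K)$, where $K\subset J$ and $i,i'$ are distinct variables outside $K$. We require that the equations imply $v_i=v_{i'}$.
\end{enumerate}
A {\it state} is a vector $v\in\mathbb R^J$ satisfying the equations. The system has {\it width at most $k$} if it comes with a finite tree and a set $J_q\subset J$ of at most $k$ variables for each vertex $q$, subject to two conditions. The vertices whose sets contain a given variable form a non-empty subtree, and the variables of each equation or flip lie in a single $J_q$.

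A set $C$ of states is {\it symmetric} if for each flip $(i,i',K)$ and each $v\in C$, there is $v'\in C$ that agrees with $v$ on $K$ and has $v'_i=-v_i$. A set $B$ of integer states is {\it saturated} if for each flip, each $v\in B$, and each integer $u$ with
$$|u|\leq|v_i|\quad\hbox{and}\quad u\equiv v_i\pmod 2,$$
there is $v'\in B$ that agrees with $v$ on $K$ and has $v_i'=u$.

Below, absolute values, inequalities and rounding of vectors are taken coordinatewise.

\begin{lemma}\label{matrices}
From an instance one can compute a finite set $\mathcal M$ of $26\times26$ matrices, with non-negative dyadic rational entries, that preserve the last coordinate and have the following properties.
\begin{enumerate}
\item If the instance has a solution, then every vector with non-zero last coordinate has unbounded orbit under the semigroup generated by $\mathcal M$.
\item If it has no solution, then the smallest set $\mathcal O\subset\mathbb N^{26}$ that contains $(0,\ldots,0,2)$ and is closed under the maps $p\mapsto\lceil Mp\rceil$, $M\in\mathcal M$, is finite.
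\end{enumerate}
\end{lemma}

\begin{proof}
Take the alphabet to be $\{1,3\}$, and write $[\sigma]$ for the number with base $8$ expansion $0.\sigma$. Let $G_a$ be the $5\times5$ matrix that sends $(R,s,\bar s,t,\bar t)$ to $(R,s',\bar s',t',\bar t')$, where
$$s'=[\sigma_a]R+8^{-|\sigma_a|}s,\qquad
\bar s'=\big(1-[\sigma_a]-8^{-|\sigma_a|}\big)R+8^{-|\sigma_a|}\bar s,$$
and $t',\bar t'$ are defined in the same way from $\tau_a$. Its entries are non-negative. Put $\epsilon=(1,0,1,1,0)$. For a finite sequence $w=a_1\cdots a_l$, with concatenations $\sigma_w$ and $\tau_w$, we have
$$\epsilon_w:=G_{a_1}\cdots G_{a_l}\,\epsilon=(1,\ s_w,\ 1-s_w,\ t_w,\ 1-t_w),$$
where $s_w=[\sigma_w]$ and $t_w=[\tau_w]+8^{-|\tau_w|}$.

If $w$ is non-empty, the last digit of $t_w$ is $2$ or $4$. So $s_w\neq t_w$ for all $w$. Prefixes of a solution give $|s_w-t_w|\to0$. Conversely, if $|s_w-t_w|\to0$ along some list of finite sequences, then their lengths tend to infinity, and a subsequence converges to an infinite sequence. This is a solution, since infinite expansions with digits $1$ and $3$ are unique. Hence
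$$\theta_w:=1-(s_w-t_w)^2\in[0,1),$$
and $\sup_w\theta_w=1$ if and only if the instance has a solution.

Write $\mathbb R^{26}=(\mathbb R^5\otimes\mathbb R^5)\oplus\mathbb R$. Let $\theta$ be the linear form $(\bar s+t)\otimes(s+\bar t)$ on the first summand. It has non-negative integer coefficients, and $\theta(\epsilon_w\otimes\epsilon_w)=\theta_w$. The set $\mathcal M$ consists of the matrices
$$M_a(p,h)=\big((G_a\otimes G_a)p,\ h\big),\qquad
M_\ast(p,h)=\big((\theta(p)+h)\,\epsilon\otimes\epsilon,\ h\big).$$
The matrix $M_\ast$ takes every vector to one of the form $(R\,\epsilon\otimes\epsilon,h)$. On such vectors, $M_\ast M_{a_1}\cdots M_{a_l}$ acts by $R\mapsto\theta_wR+h$. Under iteration, $R$ converges to $h/(1-\theta_w)$. This proves part 1.

For part 2, let $\theta^\ast=\sup\theta_w<1$. The matrices $G_a\otimes G_a$ are lower triangular. Their first diagonal entry is $1$ and the others are at most $1/8$. So on the hyperplane where the first coordinate vanishes, there is a norm in which they all have operator norm at most $1/2$. They preserve the first coordinate, so the errors made in rounding up their values on integer vectors lie in this hyperplane. Starting from $(R\,\epsilon\otimes\epsilon,2)$ with $R\in\mathbb N$, any sequence of rounded maps $M_a$ therefore produces a vector
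$$(R\,\epsilon_w\otimes\epsilon_w+e,\ 2),$$
where $e$ is bounded independently of $R$ and $w$. The integer matrix $M_\ast$ takes this to $(R'\epsilon\otimes\epsilon,2)$ with $R'\leq\theta^\ast R+c$, for a constant $c$. We begin with $R=0$, so $R$ never exceeds $c/(1-\theta^\ast)$, and $\mathcal O$ is bounded.
\end{proof}

\begin{theorem}\label{system}
From an instance one can compute a system of width at most $200$, having exactly one equation with $c=1$, such that:
\begin{enumerate}
\item If the instance has a solution, then no non-empty bounded convex set of states is symmetric.
\item If it has no solution, then there is a non-empty finite saturated set of integer states.
\end{enumerate}
\end{theorem}

\begin{proof}
We first work with no equations and with flips of a more general form: ``flip $\alpha$, keeping $\beta_1,\ldots,\beta_s$'', where $\alpha$ and the $\beta$'s are affine functions with integer coefficients. Symmetric and saturated sets are defined as before, with $\alpha$ in place of $v_i$ and the $\beta$'s in place of the variables in $K$. At the end we return to the standard form.

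Choose $r\geq1$ so that $2^rM$ is an integer matrix for all $M\in\mathcal M$. The variables are a scalar $x$ and the coordinates of vectors
$$y,\quad b,\quad b',\quad z^{M,l}\quad(M\in\mathcal M,\ 1\leq l\leq r)$$
in $\mathbb R^{26}$. Put
$$z^{M,0}=2^rMy,\qquad w^{M,l}=2z^{M,l}-z^{M,l-1}.$$
Call each of $(z^{M,r},b)$, $(b,b')$ and $(b',y)$ a {\it link}. The flips are as follows.
\begin{enumerate}
\item[(a)] For all $M,l,i$, flip $w^{M,l}_i$, keeping $z^{M,l-1}$ and the other coordinates of $w^{M,l}$.
\item[(b)] For each link $(\xi,\eta)$ and each $i$, flip $\xi_i-\eta_i$, keeping $\xi_i+\eta_i$ and the other coordinates of $\xi$ and $\eta$.
\item[(c)] Flip $x-1$, keeping nothing. Flip $x-y_{26}$, keeping nothing.
\end{enumerate}

\medskip
\noindent(i) {\it If the instance has a solution, then no non-empty bounded convex set $C$ is symmetric.}
\medskip

Suppose $C$ is such a set, and write $\xi(C)$ for the set of values of $\xi$ on $C$. By (a), the set of values of $(z^{M,l-1},w^{M,l})$ on $C$ is invariant under sign changes of the coordinates of $w^{M,l}$. It is convex, so it is also invariant under setting $w^{M,l}=0$. Hence $\frac12z^{M,l-1}(C)\subset z^{M,l}(C)$, and so $My(C)\subset z^{M,r}(C)$.

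By (b), the set of values of a link $(\xi,\eta)$ is invariant under interchanging $\xi_i$ and $\eta_i$, for each $i$. So it is invariant under interchanging $\xi$ and $\eta$. Thus
$$My(C)\subset z^{M,r}(C)=b(C)=b'(C)=y(C)\qquad\hbox{for all }M\in\mathcal M.$$
By part 1 of lemma \ref{matrices}, $y_{26}$ vanishes on $C$. Then by (c), the non-empty bounded set $x(C)$ is symmetric about both $0$ and $1$, which is impossible. This proves (i).

\medskip
\noindent(ii) {\it If the instance has no solution, then there is a non-empty finite saturated set.}
\medskip

Let $\Omega$ be the set of real vectors $p$ such that $0\leq p\leq o$ for some $o\in\mathcal O$. It is bounded, and $M\Omega\subset\Omega$ for all $M\in\mathcal M$. Let $B$ be the set of integer points that satisfy three conditions:
\begin{enumerate}
\item[(B1)] $|z^{M,l-1}|+|w^{M,l}|\in2^{r-l+1}\Omega$ for all $M$ and $1\leq l\leq r$.
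\item[(B2)] $|\xi|+|\eta|\in\Omega$ for every link $(\xi,\eta)$.
\item[(B3)] $x\in\{0,1,2\}$, and $x=0$ unless $y=0$.
\end{enumerate}
Condition (B1) implies $|z^{M,l}|\in2^{r-l}\Omega$. So $B$ is finite, and it contains $0$.

Suppose $z^{M,l-1}$ is an integer vector with $|z^{M,l-1}|\in2^{r-l+1}\Omega$, and put $z^{M,l}=\lceil z^{M,l-1}/2\rceil$. Then $|z^{M,l-1}|+|w^{M,l}|$ is obtained from $|z^{M,l-1}|$ by rounding up to even integers. The points of $2^{r-l+1}\mathcal O$ have even coordinates, so (B1) holds at level $l$. We may repeat this at the later levels, and we call the process {\it completing by rounding}. It can be started from any integer vector $y$ with $|y|\in\Omega$, because $|z^{M,0}|\leq2^rM|y|\in2^r\Omega$.

Now take a point of $B$, a flip, and an allowed new value $u$ for the flipped function. We construct the required point of $B$.

For a flip of type (a), the parity of $u$ lets us achieve the new value by an integer change in $z^{M,l}_i$. This does not increase $|w^{M,l}|$. Complete the later levels for $M$ by rounding, set $b=b'=0$, and leave the rest unchanged.

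For a flip of type (b), the new values of $\xi_i$ and $\eta_i$ are integers. The quantity
$$|\xi_i|+|\eta_i|=\max\big(|\xi_i+\eta_i|,\ |\xi_i-\eta_i|\big)$$
does not increase, so (B2) still holds for this link. If the link is $(z^{M,r},b)$ or $(b,b')$, set all variables outside the link equal to $0$. The only non-zero instance of (B1) is then $2|z^{M,r}|\in2\Omega$, which holds. If the link is $(b',y)$, set $b=0$ and $x=0$, and complete all levels by rounding from $y$. In each case (B1)--(B3) hold.

For type (c), note that $|y_{26}|\leq2$ on $B$. So $x-1$ takes values in $\{-1,0,1\}$ and $x-y_{26}$ takes values in $\{-2,\ldots,2\}$. Each value of $x-1$ occurs with all other variables $0$. Each value of $x-y_{26}$ occurs with $x=0$, $b=b'=0$ and $y=(0,\ldots,0,y_{26})$, completed by rounding. This proves (ii).

\medskip

It remains to reach the standard form. Begin with the tree that has a central vertex and, for each $M$, a path of $r$ further vertices leaving it. Put $x,y,b,b'$ in every set. In the $l^{th}$ set on the path for $M$, also put $z^{M,l}$ and, if $l>1$, $z^{M,l-1}$. Each set has at most $131$ variables, and the functions in any one flip depend on the variables of a single set.

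For each flip, attach a new path at a vertex with such a set. Along this path we compute two copies of $\alpha$, and the at most $51$ kept functions, one after another. To compute a function, start with a new variable and the equation saying it is $0$. Then repeatedly pass from the current variable $a$ to a new variable $a'$, using an equation
$$a+a'=0\qquad\hbox{or}\qquad a+t+a'=0,$$
where $t$ is one of the original variables of the set. Two such steps add or subtract $t$. For the single function $x-1$, we also allow $t$ to be a new variable with the equation $t=1$.

Each set on the new path contains the original set, the finished functions, the two variables of the current step, and the constant if it is used. So it has at most $187$ elements. The last set contains all the variables of the flip, which now has the form $(i,i',K)$. Every new variable is an integer affine function of the original ones. So states correspond affinely to points of the original space, and integer states to integer points. The theorem follows from (i) and (ii).
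\end{proof}

\section{Vertex Groups That Impose Equations}\label{Add}

Let $P$ be the reflection group of a regular right-angled hexagon in $\mathbb H^2$. Let $Z\cong D$ be generated by the reflections in two opposite sides. It stabilizes their common perpendicular. The translates of this geodesic are pairwise disjoint and have no common endpoints. Also $P$ splits visually over $Z$, and the coset $Z$ divides the Cayley graph of $P$ into two {\it half-planes}.

For a non-empty finite set $I$ and $m\geq1$, let $Q(I,m)$ be obtained by attaching $m$ copies of $P$ to $D_I\times Z$ along $Z$. This is a right-angled Coxeter group with a star-shaped visual decomposition. Call the cosets of $D_I\times Z$ {\it flats}, and the cosets of the copies of $P$ {\it planes}. The planes adjacent to a flat are indexed by $D_I\times\{1,\ldots,m\}$.

\begin{proposition}\label{addnec}
Suppose $\phi:Q(I,m)\to Q(I,m')$ is a quasi-isometry that preserves $D_j$-lines for all $j\in I$. Then for every $g$,
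$$\prod_{j\in I}\lambda_j(g)=m/m'.$$
\end{proposition}

\begin{proof}
Fix $j\in I$. Each flat is a union of $D_j$-lines. By lemma \ref{proj}, no $D_j$-line lies in a neighborhood of a $Z$-line. So two $D_j$-lines are at finite Hausdorff distance exactly when they lie in the same flat. Hence $\phi$ induces a bijection of flats, and it takes each flat to within a uniformly bounded Hausdorff distance of the corresponding one.

We may assume $g=1$, and that $F=D_I\times Z$ corresponds to $F'=D_I\times Z$. Moving along a $D_j$-line in $F$ changes every coordinate of the image, other than the $j^{th}$, by a bounded amount. So up to bounded error, $\phi$ maps $D_I\times\{1\}$ to a coset of $D_I$ by a product $\prod\phi_j$ of quasi-isometries of $\mathbb Z$.

The half-planes adjacent to $F$ are indexed by $D_I\times\{1,\ldots,2m\}$. If $F_1\neq F$ is a flat, the path from $F$ to $F_1$ in the Bass-Serre tree first enters a plane, and leaves it through a $Z$-line in one of its two half-planes. We say $F_1$ lies {\it beyond} that half-plane. Neighborhoods of distinct $Z$-lines of a plane have bounded intersection. So every flat other than $F$, and every plane not adjacent to $F$, meets $N_R(F)$ in a bounded set. All flats and planes are one-ended.

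\medskip
\noindent$(\ast)$ {\it Flats $F_1,F_2\neq F$ lie beyond the same half-plane if and only if, for every $R$, the unbounded components of $F_1-N_R(F)$ and $F_2-N_R(F)$ can be joined outside $N_R(F)$.}
\medskip

If the half-planes differ, then $F$ separates them. Suppose they are the same. By one-endedness, we can travel outside $N_R(F)$ from $F_1$ back through the tree, passing from each vertex space to the next far out along their common line. We arrive at points of the half-plane that are arbitrarily far from its boundary line. The same holds for $F_2$. In a half-plane, any two points sufficiently far from the boundary line can be joined outside its $R$-neighborhood. This proves $(\ast)$.

The condition in $(\ast)$ is invariant under quasi-isometries. So $\phi$ induces a bijection
$$D_I\times\{1,\ldots,2m\}\to D_I\times\{1,\ldots,2m'\}.$$
Beyond a half-plane attached at $e\in D_I$, there is a flat within uniformly bounded distance of $(e,1)$. The corresponding flat comes within uniformly bounded distance of $\phi(e,1)$, and any path from it to $F'$ meets the line along which its half-plane is attached. Hence the first coordinate of the bijection is a bounded distance from $\prod\phi_j$. Counting the half-planes over the box $[-N,N]^I$ gives
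$$2m\,(2N)^{|I|}=2m'\prod_{j\in I}|\phi_j(N)-\phi_j(-N)|+O(N^{|I|-1}).$$
Divide by $(2N)^{|I|}$ and take the limit along $\omega$.
\end{proof}

\begin{proposition}\label{addsuf}
Suppose $v\in\mathbb Z^I$ and $3^{\sum v_j}=m/m'$. Then there is a quasi-isometry $\psi_v:Q(I,m)\to Q(I,m')$ that is $\{v\}$-linear along $D_I$ and starts with $v$.
\end{proposition}

\begin{proof}
We work outward in the Bass-Serre tree, identifying all the copies of $P$. Map the flat $D_I\times Z$ by $L_v\times id$.

Suppose a flat has been mapped by $h(e,t)\mapsto h'(L_v(e),t)$. Match its adjacent planes with those of its image, using a fixed bijection from part 2 of lemma \ref{bij}. If we entered the flat through a plane, alter this bijection by a transposition so that it respects the match already made. Only finitely many alterations occur, since the entering planes are attached at $e=1$ on both sides. If a new plane attached at $e$ is matched with one attached at $e'$, map it by $hep\mapsto h'e'p$.

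Suppose a plane has been mapped by $hp\mapsto h'p$. Map the new flat attached along $hpZ$ by $hp(e,t)\mapsto h'p(L_v(e),t)$.

Lemma \ref{glue} combines these maps into a quasi-isometry. Each coset of $D_I$ lies in a unique flat, so the formulas for the flats give the last assertion.
\end{proof}

\section{Vertex Groups That Impose Flips}\label{Refl}

We use the upper half-space model of $\mathbb H^3$, with boundary $\mathbb C\cup\{\infty\}$. In this section $i=\sqrt{-1}$. Let $A$ be the reflection group of the right-angled ideal octahedron with vertices
$$\infty,\quad0,\quad1,\quad i,\quad1+i,\quad(1+i)/2.$$
Four of its faces lie over the sides of the unit square. The other four lie in the hemispheres of radius $1/2$ centered at the midpoints of those sides. The group $A$ is a non-uniform lattice and a right-angled Coxeter group.

The stabilizer of $\infty$ is a visual subgroup $D_x\times D_y$. Here $D_x$ is generated by the reflections in ${\rm Re}\,z=0,1$, and $D_y$ by the reflections in ${\rm Im}\,z=0,1$. The elements of $D_x\times D_y=\mathbb Z^2$ correspond to the unit squares of $\mathbb C$, and its cosets correspond to the points of the orbit $\Xi=A\infty$. Let $A^+$ be the orientation preserving subgroup of $A$.

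\begin{lemma}\label{orbit}
Every element of $A^+$ is given by a matrix over $\mathbb Z[i]$ with determinant $\pm1$. The orbit $\Xi$ consists of the points $a/c$ with $a,c\in\mathbb Z[i]$ coprime and $c\equiv0\pmod2$.
\end{lemma}

\begin{proof}
The reflections in the vertical faces are $z\mapsto\bar z$, $\bar z+2i$, $-\bar z$ and $2-\bar z$. The reflection in the hemisphere with center $\zeta$ is complex conjugation followed by
$$\begin{pmatrix}2\zeta&\frac12-2|\zeta|^2\\ 2&-2\bar\zeta\end{pmatrix}.$$
Here $2\zeta\in\mathbb Z[i]$ and $|\zeta|^2\in\{1/4,5/4\}$, and the determinant is $-1$. So each generator is complex conjugation followed by a matrix over $\mathbb Z[i]$ with determinant $\pm1$ and even lower left entry. Such maps preserve the set of points with even denominator.

The lattice $A^+$ has finite index in $PGL_2(\mathbb Z[i])$, so its parabolic fixed points are the points of $\mathbb Q(i)\cup\{\infty\}$. Each of these is $A$-equivalent to a vertex of the octahedron. Among the six vertices, only $\infty=1/0$ has even denominator. (Note that $(1+i)/2=1/(1-i)$.)
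\end{proof}

The orientation preserving commensurator of $A$ is $PGL_2(\mathbb Q(i))$ (see \cite{MR}). Each element $g$ of the commensurator induces a quasi-isometry of $A$: identify $A$ with an orbit in $\mathbb H^3$, apply $g$, and move to a nearest orbit point. Schwartz's theorem \cite{Sc} states that every quasi-isometry of a non-uniform lattice in ${\rm Isom}(\mathbb H^3)$ is a bounded distance from one induced by its commensurator.

Suppose $g\in PGL_2(\mathbb Q(i))$ and $g\Xi=\Xi$. Represent $g$ by a matrix over $\mathbb Z[i]$ with coprime entries and determinant $\Delta$. For $\xi=a/c\in\Xi$ in lowest terms, let $\delta(\xi)$ be a greatest common divisor of the entries of $g\binom ac$. It divides $\Delta$. Choose $\gamma,\gamma'\in A^+$ with $\gamma\infty=\xi$ and $\gamma'\infty=g\xi$. By lemma \ref{orbit}, the matrix $\gamma'^{-1}g\gamma$ is upper triangular with determinant $\pm\Delta$, and its upper left entry is a unit times $\delta(\xi)$. So it acts on $\mathbb C$ by
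\begin{equation}\label{mult}
z\mapsto\mu(\xi)z+\hbox{constant},\qquad\mu(\xi)=\pm\,\delta(\xi)^2/\Delta.
\end{equation}
There are only finitely many values of $\mu(\xi)$. Hence the quasi-isometry induced by $g$ takes $\gamma(D_x\times D_y)$ to $\gamma'(D_x\times D_y)$ by the map (\ref{mult}), up to an error that is bounded independently of $\xi$.

\begin{proposition}\label{flipsuf}
For $u\in\mathbb Z$, let $B_u$ be the set of pairs $(u',u')$ with $|u'|\leq|u|$ and $u'\equiv u\pmod2$. There is a quasi-isometry $\chi_u$ of $A$ that is $B_u$-linear along $D_x\times D_y$ and starts with $(u,u)$.
\end{proposition}

\begin{proof}
Let $\chi_u$ be induced by $g(z)=3^uz$. By lemma \ref{orbit}, $g$ permutes $\Xi$. We have $\Delta=3^{|u|}$, and $3$ is prime in $\mathbb Z[i]$. So $\delta(\xi)$ is a unit times $3^l$ with $0\leq l\leq|u|$, and $\mu(\xi)=\pm3^{2l-|u|}$. The group $D_x\times D_y$ contains $z\mapsto-z$ and a lattice of translations. So the sign and the constant in (\ref{mult}) can be absorbed into the choice of $\gamma'$, up to bounded error. At $\xi=\infty$ the map is $z\mapsto3^uz$.
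\end{proof}

\begin{proposition}\label{flipnec}
Suppose $\phi$ is a quasi-isometry of $A$ that preserves $D_x$-lines. Then the slopes $\lambda_x(\gamma)$, for $\gamma\in A$, have a maximum and a minimum, and these are reciprocal.
\end{proposition}

\begin{proof}
By Schwartz's theorem we may assume $\phi$ is induced by an element $g$ of the commensurator. Composing with a reflection in $A$, we may assume $g\in PGL_2(\mathbb Q(i))$. A $D_x$-line converges in $\mathbb H^3$, in both directions, to the corresponding point of $\Xi$. Since $D_x$-lines are preserved, $g\Xi=\Xi$. By (\ref{mult}), the slopes are the numbers $|\delta(\xi)^2/\Delta|$ for $\xi\in\Xi$.

We first show that $\delta(\xi)^2/\Delta$ is a unit at the prime $1+i$. Complete $\mathbb Q(i)$ at this prime, and use the coordinate $c/a$ on the projective line. By lemma \ref{orbit}, the closure of $\Xi$ is the disc $|c/a|\leq|2|$, and $g$ maps this disc onto itself. The pole of $g$ is outside the disc. So by the ultrametric inequality, $g$ multiplies all distances in the disc by one constant, and this constant must be $1$. The numerators of points of $\Xi$ are units at $1+i$, so the derivative of $g$ at $\xi$ is a unit times $\Delta/\delta(\xi)^2$. The claim follows.

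Let $\Delta_0$ and $\delta_0(\xi)$ be the parts of $\Delta$ and $\delta(\xi)$ prime to $1+i$. The slopes are then the numbers $|\delta_0(\xi)|^2/|\Delta_0|$, and they lie between $|\Delta_0|^{-1}$ and $|\Delta_0|$. By the Smith normal form,
$$g=g_1\begin{pmatrix}1&0\\0&\Delta\end{pmatrix}g_2\qquad\hbox{with }g_1,g_2\in GL_2(\mathbb Z[i]).$$
Thus $\delta(\xi)$ is the greatest common divisor of $\Delta$ and the first entry of $g_2\binom ac$.

By the Chinese remainder theorem, we can choose $a\equiv1$ and $c\equiv0$ modulo $2$ so that $g_2\binom ac$ is congruent modulo $\Delta_0$ to whichever of $\binom10$ and $\binom01$ we please. Any common factor of $a$ and $c$ is prime to $2\Delta_0$ and may be removed. This gives points of $\Xi$ at which $\delta_0$ is a unit, and points at which it is a unit times $\Delta_0$. So both bounds are attained.
\end{proof}

\section{The Coxeter Groups of a System}\label{Groups}

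Suppose a system of width at most $k$ is given, with $k\geq1$. Put $n=k+2$ and $T=\mathbb Z_2\ast\mathbb Z_2\ast\mathbb Z_2$. Take a copy $D_j$ of $D$ for each variable $j$. We define a right-angled Coxeter group $W$ by a visual decomposition with four kinds of vertex groups. In the first three kinds, each vertex group has its own new copy of $D^n$, called its {\it padding}.
\begin{enumerate}
\item For each vertex $q$ of the tree of the system, take
$$H_q=D_{J_q}\times T\times D^n,$$
with a new copy of $T$. If $q$ and $q'$ are adjacent, amalgamate $H_q$ and $H_{q'}$ over $D_{J_q\cap J_{q'}}$.

\item For each equation $\sum_{j\in I}v_j=c$, take
$$Q(I,3^c)\times D^n.$$
Attach it along $D_I$ to one $H_q$ with $I\subset J_q$.

\item For each flip $(i,i',K)$, take
$$A\times D_K\times D^n,$$
with a new copy of $A$ in which $D_x=D_i$ and $D_y=D_{i'}$. Attach it along $D_i\times D_{i'}\times D_K$ to one $H_q$ containing this subgroup.

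\item Call a copy of $D$ {\it marked} if it belongs to a variable, or if it is a factor of the padding of a group of the second or third kind. Number the marked copies $D_1,D_2,\ldots$. For each marked $D_j$, take a path of vertex groups $F_{j,0},\ldots,F_{j,j}$, called {\it markers}, with
$$F_{j,l}\cong D^n\quad(l<j),\qquad F_{j,j}\cong D^{n+1}.$$
One factor of $F_{j,0}$ is $D_j$. Attach $F_{j,0}$ along $D_j$ to an $H_q$ containing it if $j$ is a variable, and otherwise to the group whose padding contains $D_j$. Amalgamate consecutive markers over one factor. A marker with two edges uses different factors for them. All other factors are new.
\end{enumerate}
Define $W'$ in the same way, but with $Q(I,1)$ in place of $Q(I,3^c)$ for every equation.

Every edge group is a product of at most $k$ copies of $D$, so lemma \ref{vertex} applies. The markers are virtually abelian, and the other vertex groups have exponential growth.

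\begin{proposition}\label{nec}
If $W$ and $W'$ are quasi-isometric, then the system has a non-empty bounded convex symmetric set of states.
\end{proposition}

\begin{proof}
Let $\Phi:W\to W'$ be a quasi-isometry. By lemma \ref{vertex}, it induces a bijection of vertex spaces. By growth, this bijection takes cosets of markers to cosets of markers of the same dimension.

\medskip
\noindent(i) {\it $\Phi$ preserves $D_j$-lines for every marked $D_j$.}
\medskip

Call two vertex spaces {\it related} if some of their neighborhoods have unbounded intersection. This relation is preserved by $\Phi$. By lemma \ref{proj}, related vertex spaces are cosets of groups that have generators in common. The cosets of adjacent vertex groups through one point are related when the edge group is infinite.

So a coset of a marker is a coset of $F_{j,0}$ exactly when it has the following two properties. It is related to a vertex space of exponential growth. And a shortest sequence of related marker cosets, leading from it to one of dimension $n+1$, has $j$ steps. Therefore $\Phi$ takes cosets of $F_{j,0}$ to cosets of $F_{j,0}$.

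Each $D_j$-line lies in both a coset of $F_{j,0}$ and a vertex space of exponential growth. Its image is uniformly close to two vertex spaces of the same two descriptions. The only generators their groups can share are those of $D_j$. By lemma \ref{proj}, the image lies in a uniform neighborhood of a $D_j$-line. Being a quasi-line, it is at uniformly bounded Hausdorff distance from that line. The same argument applies to a quasi-inverse, and (i) is proved.

\medskip

Let $V=U\times U_0$ be a vertex group of the second or third kind. Here $U$ is $Q(I,3^c)$ or $A$, and $U_0$ is the product of the remaining factors, all of which are marked. Let $V'=U'\times U_0$ be the corresponding vertex group of $W'$.

\medskip
\noindent(ii) {\it For each $g\in W$, the restriction of $\Phi$ to $gV$ induces a quasi-isometry $\phi:U\to U'$. For each variable $j$ with $D_j\subset U$, the map $\phi$ preserves $D_j$-lines, and its slope on $\gamma D_j$ is the slope of $\Phi$ on $g\gamma D_j$.}
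\medskip

The vertex space corresponding to $gV$ has exponential growth. By (i), a neighborhood of it contains a line of one of the padding factors of $V$. So by lemma \ref{proj} it is a coset of $V'$. After translating and projecting, we obtain a quasi-isometry $V\to V'$. By (i) and lemma \ref{proj}, it preserves the lines of every marked copy of $D$ in $V$.

Any two points of a coset of $U_0$ are joined by boundedly many segments of lines of factors of $U_0$. So the image of such a coset lies in a uniform neighborhood of a coset of $U_0$. The same holds for a quasi-inverse. The map therefore descends to a quasi-isometry $U\to U'$. The $D_j$-lines with $D_j\subset U$ project isometrically to $U$, and (ii) follows.

\medskip

For $g\in W$, define $v(g)\in\mathbb R^J$ by
$$v(g)_j=\log_3\lambda_j(g).$$
These vectors form a bounded set. By (ii) and proposition \ref{addnec}, each $v(g)$ satisfies all the equations. Let $C$ be their convex hull. It is a non-empty bounded convex set of states.

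Consider a flip $(i,i',K)$, with its copy of $A$. This copy commutes with $D_K$, so the vectors $v(g\gamma)$, for $\gamma\in A$, all agree with $v(g)$ on $K$. By (ii) and proposition \ref{flipnec}, their $i^{th}$ coordinates have maximum $\rho$ and minimum $-\rho$, for some $\rho\geq|v(g)_i|$. So some convex combination of two of them agrees with $v(g)$ on $K$ and has $i^{th}$ coordinate $-v(g)_i$. Taking convex combinations over different $g$, we see that $C$ is symmetric.
\end{proof}

\begin{proposition}\label{suf}
If the system has a non-empty finite saturated set $B$ of integer states, then $W$ and $W'$ are quasi-isometric.
\end{proposition}

\begin{proof}
Extend each $v\in B$ to the other copies of $D$ that occur in edge groups. Give it the value $0$ on the marked padding factors. Then give it the value $v_j$ on each factor shared by consecutive markers $F_{j,l}$ and $F_{j,l+1}$.

For each $v\in B$ and each vertex group $V$ of $W$, define a quasi-isometry $f_v:V\to V'$ as follows.
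\begin{enumerate}
\item On $H_q$, use $L_v\times id\times id$.
\item On $Q(I,3^c)\times D^n$, use $\psi_v\times id$. Proposition \ref{addsuf} applies because $\sum_{j\in I}v_j=c$.
\item On $A\times D_K\times D^n$, use $\chi_{v_i}\times L_v\times id$, with $\chi_{v_i}$ from proposition \ref{flipsuf}.
\item On $F_{j,l}$, scale the factors that are edge groups by $3^{v_j}$. If there are two of them, scale a third factor by $3^{-v_j}$. Use the identity on the other factors.
\end{enumerate}

We claim that $f_v$ is $B$-linear along each edge group $E$ incident to $V$, and starts with $v$. For the edge group $D_I$ in case 2, this is proposition \ref{addsuf}. For the edge group $D_i\times D_{i'}\times D_K$ in case 3, it follows from proposition \ref{flipsuf} and the saturation of $B$. (Recall that $v'_i=v'_{i'}$ for every state $v'$.)

In all other cases $E$ is a direct factor of $V$, and $f_v=L_v\times\bar f$, where $\bar f$ is a quasi-isometry between the complementary factors. In cases 1--3 the complementary factors are non-amenable. In case 4 the map $\bar f$ is diagonal, and the product of its scale factors is $1$. So by lemma \ref{bij}, $\bar f$ is a bounded distance from a bijection. After a transposition, this bijection fixes the identity. This proves the claim.

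Now we work outward in the Bass-Serre tree of $W$. Map one vertex group by some $f_v$. Suppose the vertex space $gV$ has been mapped by $gp\mapsto g'f_v(p)$. Consider an edge at this vertex that has not yet been treated. By the claim, its edge space can be written $ghE$, and there are $h'\in V'$ and $v'\in B$ such that $f_v(he)$ is uniformly close to $h'L_{v'}(e)$ for $e\in E$. Let $ghV_1$ be the vertex space at the other end of the edge. Map it by
$$ghp\mapsto g'h'f_{v'}(p),\qquad p\in V_1.$$
Since $f_{v'}$ starts with $v'$, the two maps agree on $ghE$ up to bounded error, and they match this edge with the same edge of the tree of $W'$.

At every vertex the incident edges are matched bijectively, so we obtain an isomorphism of Bass-Serre trees. Only finitely many maps $f_v$ are used, so all constants are uniform. Apply lemma \ref{glue}.
\end{proof}

\begin{example}
Consider the equations $v_1=1$, $v_1+v_2=0$ and $v_2+v_3=0$. Their only state is $(1,-1,1)$. With no flips, $W$ and $W'$ are quasi-isometric by proposition \ref{suf}. Now add the flip $(1,3,\emptyset)$. This attaches the same new vertex groups to both $W$ and $W'$. No non-empty set of states is now symmetric, so by proposition \ref{nec} the new groups are not quasi-isometric.
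\end{example}

\medskip
\noindent{\bf Proof of theorem \ref{main}:}
Given an instance, compute the system of theorem \ref{system}, and form $W$ and $W'$ with $k=200$. If the instance has a solution, then $W$ and $W'$ are not quasi-isometric, by proposition \ref{nec}. If it has none, then they are quasi-isometric, by proposition \ref{suf}. This proves part 1, and with Ruohonen's theorem it proves the first assertion.

Every complete subgraph of a defining graph lies in the graph of a vertex group. Each vertex group has dimension at most $k+n+1=403$. This proves part 2.

The decompositions of $W$ and $W'$ differ only at the one equation with $c=1$. The two vertex groups there are $Q(I,3)\times D^n$ and $Q(I,1)\times D^n$, and these are quasi-isometric by proposition \ref{addsuf}. This proves part 3. $\Box$

\medskip
\noindent{\bf Proof of corollary \ref{cor}:}
The commutator subgroup of a right-angled Coxeter group has finite index and acts freely on the Davis complex. The quotient is a compact special cube complex (see \cite{HW}), and it can be computed from the defining graph. This gives the first assertion.

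For fixed constants, a diagonal argument shows that a quasi-isometry and quasi-inverse fixing the identity exist if and only if they exist on all finite balls. Each ball can be checked, so their non-existence can be certified in finite time. If the function $f$ existed, the pairs of right-angled Coxeter groups that are not quasi-isometric would be recursively enumerable. By theorem \ref{main}, so would the instances with a solution. The instances with no solution are also recursively enumerable, so the infinite Post correspondence problem would be solvable. $\Box$

\begin{thebibliography}{99}
\bibitem{AB} P. Abramenko and K. S. Brown, {\it Buildings: Theory and Applications}, Graduate Texts in Math., vol. {\bf 248}, Springer, New York, 2008.
\bibitem{BGT} O. Bensaid, A. Genevois and R. Tessera, {\it Virtual splittings of right-angled Artin groups}, arXiv:2603.29008.
\bibitem{BC} V. D. Blondel and V. Canterini, {\it Undecidable problems for probabilistic automata of fixed dimension}, Theory Comput. Syst. {\bf 36} (2003), 231-245.
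\bibitem{BT} V. D. Blondel and J. N. Tsitsiklis, {\it The boundedness of all products of a pair of matrices is undecidable}, Systems Control Lett. {\bf 41} (2000), 135-140.
\bibitem{BL} B. Bollob\'as and I. Leader, {\it Edge-isoperimetric inequalities in the grid}, Combinatorica {\bf 11} (1991), 299-314.
\bibitem{Ca} C. H. Cashen, {\it Quasi-isometries between tubular groups}, Groups Geom. Dyn. {\bf 4} (2010), 473-516.
\bibitem{CM} C. H. Cashen and A. Martin, {\it Quasi-isometries between groups with two-ended splittings}, Math. Proc. Cambridge Philos. Soc. {\bf 162} (2017), 249-291.
\bibitem{Da} P. Dani, {\it The large-scale geometry of right-angled Coxeter groups}, arXiv:1807.08787.
\bibitem{DT} P. Dani and A. Thomas, {\it Bowditch's JSJ tree and the quasi-isometry classification of certain Coxeter groups}, J. Topol. {\bf 10} (2017), 1066-1106.
\bibitem{Du} S. Dube, {\it Undecidable problems in fractal geometry}, Complex Systems {\bf 7} (1993), 423-444.
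\bibitem{Dy} T. Dymarz, {\it Bilipschitz equivalence is not equivalent to quasi-isometric equivalence for finitely generated groups}, Duke Math. J. {\bf 154} (2010), 509-526.
\bibitem{Ed} A. Edletzberger, {\it Quasi-isometries for certain right-angled Coxeter groups}, Groups Geom. Dyn. {\bf 18} (2024).
\bibitem{Fi} E. Fioravanti, {\it The Twist Conjecture and the Isomorphism Problem for Coxeter groups}, arXiv:2608.28348.
\bibitem{HW} F. Haglund and D. T. Wise, {\it Special cube complexes}, Geom. Funct. Anal. {\bf 17} (2008), 1551-1620.
\bibitem{MR} C. Maclachlan and A. W. Reid, {\it The Arithmetic of Hyperbolic 3-Manifolds}, Graduate Texts in Math., vol. {\bf 219}, Springer, New York, 2003.
\bibitem{Mi} M. Mihalik, {\it JSJ-decompositions of Coxeter groups over virtually abelian splittings}, arXiv:0804.3963.
\bibitem{MT} M. Mihalik and S. Tschantz, {\it Visual decompositions of Coxeter groups}, Groups Geom. Dyn. {\bf 3} (2009), 173-198.
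\bibitem{MSW} L. Mosher, M. Sageev and K. Whyte, {\it Quasi-actions on trees II: Finite depth Bass-Serre trees}, Mem. Amer. Math. Soc. {\bf 214} (2011), no. 1008.
\bibitem{Ra} D. G. Radcliffe, {\it Rigidity of graph products of groups}, Algebr. Geom. Topol. {\bf 3} (2003), 1079-1088.
\bibitem{Ru} K. Ruohonen, {\it Reversible machines and Post's correspondence problem for biprefix morphisms}, Elektron. Informationsverarb. Kybernet. {\bf 21} (1985), 579-595.
\bibitem{Sc} R. E. Schwartz, {\it The quasi-isometry classification of rank one lattices}, Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 82} (1995), 133-168.
\bibitem{Wh} K. Whyte, {\it Amenability, bilipschitz equivalence, and the von Neumann conjecture}, Duke Math. J. {\bf 99} (1999), 93-112.
\end{thebibliography}
\end{document}
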